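\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Eu}{\mathcal E}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tM}{\tilde M}
\newcommand{\ttau}{\tilde\tau}
\newcommand{\e}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title[Symplectic manifolds not birational to K\"ahler manifolds]{Simply connected symplectic manifolds which are not birational to K\"ahler manifolds}
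\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every even dimension at least six there is a simply connected closed symplectic manifold which no sequence of symplectic blow-ups, blow-downs and deformations turns into a K\"ahler manifold. The examples have the hard Lefschetz property. The obstruction is an inequality between the Todd genus and a birational invariant taken from the odd part of quantum cohomology.
\end{abstract}

\maketitle

\section*{Introduction}

McDuff \cite{McD84} found the first simply connected closed symplectic manifold with no K\"ahler structure by blowing up $\C P^5$ along a non-K\"ahler submanifold. Babenko and Taimanov \cite{BT} obtained nonformal examples in the same way. These manifolds are one blow-down away from projective space, so they do not separate symplectic from K\"ahler geometry if manifolds are classified up to the following relation.

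\vskip6pt
\noindent
{\bf Birational equivalence.} Two closed symplectic manifolds are {\it birational} if they are joined by a finite sequence of symplectic blow-ups, blow-downs and deformations of the symplectic form.
\vskip6pt

The relation goes back to Guillemin and Sternberg \cite{GS}. It is the basis of the symplectic birational geometry of Hu, Li and Ruan, and manifolds which are birationally cobordant in their sense are birational \cite[Theorem 2.2]{HLR}. A basic question is whether this geometry has any simply connected objects beyond the classical ones.

\vskip6pt
\noindent
{\bf Question.} Is every simply connected closed symplectic manifold birational to a compact K\"ahler manifold, endowed with a K\"ahler form?
\vskip6pt

This is the symplectic counterpart of the birational Kodaira problem solved by Voisin \cite{Vo06}. Without simple connectivity the fundamental group gives counterexamples. In dimension four, where only points are blown up, Gompf's manifolds \cite{Go} and the uniqueness of minimal models give a negative answer.

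In higher dimensions the centres are arbitrary symplectic submanifolds, and the usual obstructions to a K\"ahler structure are not birational invariants. A blow-up can destroy formality, the evenness of the odd Betti numbers and the hard Lefschetz property, and Cavalcanti \cite{Cav} showed that it can also create the last of these. Besides elementary invariants, such as the Todd genus, one has uniruledness \cite{HLR} and the eigenvalue multiplicities with which Cai \cite{Cai} recently distinguished the quartic threefold from $\C P^3$. To our knowledge, the question has remained open in every dimension greater than four.

Here we answer it negatively in all these dimensions (Theorem \ref{T:main}). The closest earlier result is due to Fine and Panov \cite{FP10,FP13}, who constructed simply connected symplectic 6-manifolds with $c_1=0$ and $b_3=0$. Such a manifold is not K\"ahler, since there is no room for a holomorphic 3-form. A single blow-up along a surface of positive genus removes this obstruction. Our task is therefore to tell the odd cohomology created by blow-ups from the odd cohomology which can carry holomorphic forms.

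We do so with quantum cohomology. If $M$ is not uniruled, the point class is an eigenvector of quantum multiplication by the Euler field. Let $\rho_1(M)$ be the multiplicity of the same eigenvalue on the odd cohomology. We prove that $\rho_1$ is a birational invariant (Theorem \ref{T:invariance}), and that non-uniruled K\"ahler manifolds satisfy
$$\rho_1\geq 2-2\Td,$$
where $\Td$ is the Todd genus (Theorem \ref{T:kahler}). We then construct, in each dimension, a simply connected non-uniruled manifold with $\Td=0$ and no odd cohomology.

The use of eigenspaces of the Euler field as birational invariants is an idea of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, and the algebraic meaning of uniruledness in quantum cohomology was pointed out by McDuff \cite{McD09}. Our main external tool is Iritani's blow-up theorem \cite{Ir}, which Cai \cite{Cai} carried over to symplectic manifolds. The applications in \cite{KKPY,Cai} require control of the quantum cohomology of all possible centres. We avoid this by following the point class through the blow-up, which is why the argument works in every dimension.

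Section \ref{S:blowup} collects topological facts on blow-ups and on quotients by involutions. Section \ref{S:point} defines $\rho_1$ and proves its invariance, Section \ref{S:kahler} proves the inequality, and Section \ref{S:examples} contains the examples. Symplectic manifolds are closed and connected, and cohomology has complex coefficients.

\section{Blow-ups and Resolved Quotients}\label{S:blowup}

Let $Z\subset (M^{2n},\omega)$ be a symplectic submanifold of codimension $2r\geq4$, with Hermitian normal bundle $\nu$. A neighbourhood of $Z$ is identified with a disc bundle in $\nu$, on which scalar multiplication is a Hamiltonian circle action. The blow-up $\tM$ is the symplectic cut \cite{Le} obtained by deleting a small open disc bundle and collapsing the circle orbits on its boundary. Write $\varphi:\tM\to M$ for the blow-down map, $D=\PP(\nu)$ for the exceptional divisor and $\ell$ for the class of a line in a fibre of $D$. Then $\ell$ generates the kernel of $\varphi_*$ on $H_2$ and $D\cdot\ell=-1$. Moreover \cite{McD84,GP},
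\begin{equation}\label{E:blowup}
H^k(\tM)\cong H^k(M)\oplus\bigoplus_{j=1}^{r-1}H^{k-2j}(Z),\qquad c_1(\tM)=\varphi^*c_1(M)-(r-1)[D].
\end{equation}

We write $\td$ for the Todd class, so that $\Td(M)=\int_M\td(M)$. Let $V$ be a complex vector bundle over an almost complex manifold $W$, with Chern roots $x_j$, and let $h=c_1(\OO(1))\in H^2(\PP(V))$. Then
\begin{equation}\label{E:RR}
\int_{\PP(V)}\frac{\td(\PP(V))}{1-ye^h}=\int_W\frac{\td(W)}{\prod_j(1-ye^{-x_j})}
\end{equation}
as rational functions of $y$. Indeed, the coefficient of $y^k$ is the Riemann--Roch formula for the direct image $\mathrm{Sym}^kV^*$ of $\OO(k)$, a universal identity of characteristic classes. For $y=0$ we get $\Td(\PP(V))=\Td(W)$. The following consequence is well known.

\begin{lemma}\label{L:todd}
Birational manifolds have the same Todd genus.
\end{lemma}
\begin{proof}
Deformations preserve Chern classes. The manifold $M$ is the symplectic sum of $\tM$ and $\PP(\nu\oplus\C)$ along $D$. Hence each Chern number of $M$ is the sum of those of the two pieces, minus that of the bundle $\PP(\OO(1)\oplus\C)$ over $D$. Both projective bundles have Todd genus $\Td(Z)$.
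\end{proof}

Now let $\iota$ be a symplectic involution of $M$ whose fixed set $F$, possibly disconnected, has pure codimension $2r\geq 4$. In an equivariant tubular neighbourhood $\iota$ is multiplication by $-1$, so the circle $S^1/\{\pm1\}$ acts freely on the ends of $(M\setminus F)/\iota$. Cutting along this action gives a closed symplectic manifold $M_\iota$, the {\it resolved quotient}. It contains a symplectic hypersurface $E=\PP(\nu)$ with normal bundle $\OO(-2)$. The construction can be made equivariant for any finite group of symplectomorphisms commuting with $\iota$.

If $\tM$ is the blow-up along $F$, then $M_\iota=\tM/\iota$. The projection $p:\tM\to M_\iota$ is a double cover branched along $E$, and it pulls the symplectic class back to that of $\tM$.

\begin{lemma}\label{L:quotient}
Let $x_1,\dots,x_r$ be the Chern roots of the normal bundle of $F$.
\begin{enumerate}
\item $H^k(M_\iota)\cong H^k(M)^\iota\oplus\bigoplus_{j=1}^{r-1}H^{k-2j}(F)$, equivariantly for the groups above.
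\item $\pi_1(M_\iota)\cong\pi_1(M/\iota)$.
\item If $c_1(M)=0$ in $H^2(M)$, then $c_1(M_\iota)=-\frac{r-2}{2}[E]$.
\item $\displaystyle 2\Td(M_\iota)=\Td(M)+\int_F\frac{\td(F)}{\prod_j(1+e^{-x_j})}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take invariants in \eqref{E:blowup} and note that $\iota$ is the identity on $D$. The spaces $M_\iota$ and $M/\iota$ differ only in neighbourhoods of $E$ and $F$, and $E\to F$ has simply connected fibres. So van Kampen's theorem gives (2).

Near $D$ the map $p$ is modelled on the squaring map $\OO(-1)\to\OO(-2)$. Hence $p^*TM_\iota=T\tM+\OO(2D)-\OO(D)$ in $K$-theory, and $p^*[E]=2[D]$. Together with \eqref{E:blowup} this gives (3). With $x=[D]$ it also gives
$$2\Td(M_\iota)=\int_{\tM}\td(\tM)\,\frac{2}{1+e^{-x}}=\Td(\tM)+\int_D\frac{\td(D)}{1+e^{-x}}.$$
Since $x|_D=-h$, (4) follows from Lemma \ref{L:todd} and from \eqref{E:RR} at $y=-1$.
\end{proof}

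\section{The Point Class and Blowing-up}\label{S:point}

As in \cite{Cai}, the genus zero Gromov--Witten invariants $\langle\alpha_1,\dots,\alpha_k\rangle_d$ are defined by global Kuranishi charts \cite{AMS,HS,Hi}. We take $d$ in $H_2(M;\Z)$ modulo torsion, summing over its lifts. The invariants are unchanged by deformations and satisfy the Kontsevich--Manin axioms. Since the virtual class lives on the moduli space of stable maps, they also have the following {\it support property}. If, for some tame $J$, all genus zero stable maps of class $d$ have image in a closed set, and $\alpha_1$ restricts to zero on a neighbourhood of that set, then $\langle\alpha_1,\dots,\alpha_k\rangle_d=0$.

Choose a homogeneous basis $\phi_0=1,\phi_1,\dots$ of $H^{\ev}(M)$ and put $\tau=\sum\tau^i\phi_i$. The big quantum product on $H^*(M)$ is defined by
$$\int_M(\alpha\star\beta)\cup\gamma=\sum_{d,k}\frac{Q^d}{k!}\langle\alpha,\beta,\gamma,\tau,\dots,\tau\rangle_d,$$
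with $k$ insertions of $\tau$. Its structure constants lie in the integral domain $\Lambda_M$ of series
\begin{equation}\label{E:series}
\sum_dQ^de^{\langle\tau,d\rangle}f_d(\tau),
\end{equation}
where the $f_d$ are polynomials, only finitely many of which are nonzero below any bound on $\omega(d)$. The Euler field is
$$\Eu=c_1(M)+\sum_i\left(1-\tfrac12\deg\phi_i\right)\tau^i\phi_i.$$
Let $\pt\in H^{2n}(M)$ be the point class, and denote by $\alpha^0$ the component of a class $\alpha$ in $H^0(M)$.

\begin{definition}
The manifold $M$ is {\it non-uniruled} if $\alpha\star\pt=\alpha^0\,\pt$ for all $\alpha\in H^{\ev}(M)$. In this case its {\it principal ranks} $\rho_0(M)$ and $\rho_1(M)$ are the multiplicities of $\tau^0$ as a root of the characteristic polynomial of $\Eu\star$ on $H^{\ev}(M)\otimes\Lambda_M$ and on $H^{\odd}(M)\otimes\Lambda_M$, respectively.
\end{definition}

The first condition says that $\langle\pt,\alpha_2,\dots,\alpha_k\rangle_d=0$ whenever $d\neq0$ and the $\alpha_i$ are even. It is the condition of \cite{HLR}, restricted to even insertions. Both this condition and the principal ranks are invariant under deformation.

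\subsection{The Even Rank}
Let $\tM$ be the blow-up of $M$ along a connected submanifold $Z$ of codimension $2r\geq4$, and let $\ttau$ be the parameter of its quantum product. With $Q$ the Novikov variable of $M$ and $q$ a new variable, put
$$K=\C(\!(q^{-\frac1{2r-2}})\!),\qquad R=K[\![Q,\ttau]\!],\qquad R_z=\C[z](\!(q^{-\frac1{2r-2}})\!)[\![Q,\ttau]\!].$$
The exponents of $Q$ range over a monoid of curve classes. Its nonzero elements have positive area, and finitely many lie below any bound. The Novikov variables of $\tM$ and $Z$ are sent to $R$ by
$$Q_{\tM}^d\mapsto Q^{\varphi_*d}q^{-D\cdot d},\qquad Q_Z^d\mapsto Q^dq^{-\langle c_1(\nu),d\rangle/(r-1)}.$$
We write $|_0$ for restriction to $Q=\ttau=0$, and $\delta$ for the derivation with $\delta Q^d=\omega(d)Q^d$ which kills the other variables.

Let $Y$ be one of $\tM$, $M$, $Z$, with its quantum product taken at a parameter $t\in H^{\ev}(Y)\otimes R$. The quantum connection on $H^{\ev}(Y)\otimes R_z$ consists of the operators
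$$\nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu\star{}+\mu,\qquad \nabla_v=v+z^{-1}(vt+\xi_v)\star{},$$
where $\mu$ is the grading operator and $v$ is one of $\partial/\partial\ttau^i$, $\delta$, $q\partial_q$. The class $\xi_v\in H^2(Y)$ records the action of $v$ on the Novikov variables of $Y$. It is zero for $\partial/\partial\ttau^i$ and the pull-back of $[\omega]$ for $\delta$. For $q\partial_q$ it is $-[D]$, $0$ and $-c_1(\nu)/(r-1)$ on $\tM$, $M$ and $Z$, respectively.

\begin{theorem}[Iritani \cite{Ir}, Cai \cite{Cai}]\label{T:iritani}
There are an invertible formal change of variables $\ttau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$, with $\tau\in H^{\ev}(M)\otimes R$ and $\varsigma_j\in H^{\ev}(Z)\otimes R$, and an isomorphism of $R_z$-modules
$$\Psi=(\Psi_M,\Psi_0,\dots,\Psi_{r-2}):H^{\ev}(\tM)\otimes R_z\to\left(H^{\ev}(M)\oplus H^{\ev}(Z)^{\oplus (r-1)}\right)\otimes R_z$$
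which intertwines the quantum connections at these parameters. Their leading terms satisfy:
\begin{enumerate}
\item $\tau|_0\in H^{\geq4}(M)\otimes q^{-1}\C[q^{-1}]$;
\item $\varsigma_j^0|_0$ is a nonzero constant multiple of $q^{1/(r-1)}$;
\item $\Psi_M(\varphi^*\alpha)|_0=\alpha+O(q^{-1})$ for $\alpha\in H^{\ev}(M)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For projective manifolds this is part of \cite[Theorem 5.18]{Ir}, where the leading terms are listed. The symplectic decomposition is \cite[Theorem 3.5]{Cai} and is obtained by the same construction. The leading terms involve only curves which project to points of $M$, so their computation is the same in both settings. Both papers use graded completions, which we have enlarged to $R$ and $R_z$.
\end{remark}

We first check that nothing is lost by passing to $R$.

\begin{lemma}\label{L:injective}
Let $Y$ be $M$ or $\tM$. The substitution into $R$ is injective on the subring of $\Lambda_Y$ generated by the coordinates and the structure constants of the even quantum product.
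\end{lemma}
\begin{proof}
For $\tM$ this holds because $d$ is determined by $\varphi_*d$ and $D\cdot d$. For $M$, take a nonzero series \eqref{E:series} and a class $d$ of least area with $f_d\neq0$. After substitution, the coefficient of $Q^d$ is the value of $e^{\langle\tau,d\rangle}f_d(\tau)$ at $\tau|_{Q=0}$. The series $\tau^i|_{Q=0}\in K[\![\ttau]\!]$ have independent differentials, so they are algebraically independent. Hence this coefficient is nonzero.
\end{proof}

\begin{lemma}\label{L:base}
$\Psi(\pt)|_0=(\pt,0,\dots,0)$.
\end{lemma}
\begin{proof}
At $Q=0$ only the classes $k\ell$ contribute to the quantum product of $\tM$. Their invariants with a point insertion vanish for $k>0$. To see this, fix a ball in $M\setminus Z$ and an almost complex structure on it. By monotonicity, there is a positive lower bound for the area of a nonconstant closed holomorphic curve through its centre. If the blow-up is small enough, the area of $k\ell$ is below this bound, and the support property applies. Therefore $\nabla_{q\partial_q}\pt|_0=0$, and each component of $\Psi(\pt)|_0$ is killed by $\nabla_{q\partial_q}$.

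At $Q=0$ the products of $M$ and $Z$ are the cup products. Thus $s=\Psi_M(\pt)|_0$ solves
$$zq\partial_qs+(q\partial_q\tau|_0)\cup s=0.$$
By (1), so does $\pt$, and hence so does $s-\pt$. Suppose that $s-\pt\neq0$. By (3), its leading term is $q^{-a}w$ with $a>0$. As $\tau|_0$ has only negative powers of $q$, the coefficient of $q^{-a}$ in the equation is $-azw$, a contradiction.

Similarly, $s_j=\Psi_j(\pt)|_0$, which lies in $H^{\ev}(Z)\otimes K[\![z]\!]$, solves $zq\partial_qs_j+b_j\cup s_j=0$ for a class $b_j\in H^{\ev}(Z)\otimes K$. By (2) we have $b_j^0\neq0$, so $b_j$ is invertible. Looking at the lowest power of $z$ shows that $s_j=0$.
\end{proof}

The next lemma is the main step. It says that the point class cannot be deformed to a different generator of a flat line.

\begin{lemma}\label{L:rigid}
Let $(Y,t)$ be $(M,\tau)$ or $(\tM,\ttau)$. Suppose that $s\in H^{\ev}(Y)\otimes R_z$ and $u\in R$ satisfy $s|_0=\pt$, $u|_0=0$ and
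\begin{equation}\label{E:flat}
\nabla_vs=z^{-1}(vu)\,s\qquad\text{for }v=\delta\text{ and all }v=\partial/\partial\ttau^i.
\end{equation}
Then $s=\pt$, $u=t^0$ and $Y$ is non-uniruled.
\end{lemma}
\begin{proof}
The derivation $\Delta=\delta+\sum\ttau^i\partial/\partial\ttau^i$ multiplies the monomial $Q^d\ttau^I$ by its {\it weight} $\omega(d)+|I|$. The weights form a discrete set, and only the monomial $1$ has weight zero. Write $s=\pt+s'$ and $\xi=\xi_\delta$. Equation \eqref{E:flat} gives
$$z\Delta s'+(\Delta t+\xi)\star s'-(\Delta u)s'=(\Delta u)\,\pt-(\Delta t+\xi)\star\pt,$$
and the right-hand side does not depend on $z$.

Neither $\Delta t$ nor $\Delta u$ has a term of weight zero. The weight zero part of $\xi\star$ is $\xi\cup$. This is clear for $M$, and for $\tM$ it follows from the divisor axiom, since $\langle\xi,\ell\rangle=0$. Suppose that $s'\neq0$, and let $s_w$ be its part of least weight $w>0$. Then $(wz+\xi\cup)s_w$ does not depend on $z$. But the coefficient of each power of $q$ in $s_w$ is a polynomial in $z$, and $wz+\xi\cup$ raises the degree of any nonzero polynomial. This contradiction shows that $s=\pt$.

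Now \eqref{E:flat} reads $(vt+\xi_v)\star\pt=(vu)\,\pt$. Integrating over $Y$ and using $\int_Y\alpha\star\pt=\alpha^0$, we find $vt^0=vu$. So $\Delta(u-t^0)=0$. Since $u$ and $t^0$ both vanish at $Q=\ttau=0$, they are equal. Finally, the classes $\partial t/\partial\ttau^i$ span $H^{\ev}(Y)\otimes R$, so $\alpha\star\pt=\alpha^0\,\pt$ over $R$ for every even $\alpha$. By Lemma \ref{L:injective}, $Y$ is non-uniruled.
\end{proof}

\begin{proposition}\label{P:even}
If one of $M$ and $\tM$ is non-uniruled, then so is the other, and $\rho_0(\tM)=\rho_0(M)$.
\end{proposition}
\begin{proof}
If $\tM$ is non-uniruled, its point class satisfies \eqref{E:flat} with $u=\ttau^0$, and hence so does $s=\Psi_M(\pt)$. If $M$ is non-uniruled, then $s=\Psi^{-1}(\pt,0,\dots,0)$ satisfies \eqref{E:flat} with $u=\tau^0$. In either case $s|_0=\pt$ by Lemma \ref{L:base}. Lemma \ref{L:rigid} then shows that both manifolds are non-uniruled and that
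$$\tau^0=\ttau^0\quad\text{in }R.$$

Since $\Psi$ commutes with $z\nabla_{z\partial_z}$, its restriction to $z=0$ conjugates the operator $\Eu\star$ of $\tM$ to the direct sum of those of $M$ and of the copies of $Z$. On the $j$-th copy of $Z$, the operator $(\Eu-\ttau^0)\star$ restricts at $Q=\ttau=0$ to the nonzero scalar $\varsigma_j^0|_0$ plus a nilpotent operator. So $\ttau^0$ is not an eigenvalue there. Consequently the multiplicity of $\ttau^0$ for $\tM$ equals that of $\tau^0$ for $M$, both computed over $R$. By Lemma \ref{L:injective} these multiplicities are $\rho_0(\tM)$ and $\rho_0(M)$.
\end{proof}

\begin{remark}
The first assertion is the theorem of Hu, Li and Ruan \cite{HLR}, in a version for even insertions.
\end{remark}

\subsection{The Odd Rank}
Theorem \ref{T:iritani} concerns only even cohomology. We reach the odd part by taking a product with a torus.

\begin{lemma}\label{L:torus}
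If $M$ is non-uniruled, then so is $M\times T^2$, and
$$\rho_0(M\times T^2)=2\rho_0(M)+2\rho_1(M).$$
\end{lemma}
\begin{proof}
Holomorphic spheres in $T^2$ are constant. By the product formula \cite{HS}, only classes $d\in H_2(M)$ contribute, and
$$\langle\alpha_1\otimes b_1,\dots,\alpha_k\otimes b_k\rangle_d=\pm\langle\alpha_1,\dots,\alpha_k\rangle_d\int_{T^2}b_1\cdots b_k$$
with the Koszul sign. Hence quantum multiplication respects the filtration $I^k=H^*(M)\otimes H^{\geq k}(T^2)$. Write the parameter of $M\times T^2$ as $\tau\otimes1$ modulo $I^1$. An even class congruent to $\alpha\otimes 1$ modulo $I^1$ then acts on the graded pieces as $(\alpha\star)\otimes1$, the product of $M$ being taken at $\tau$.

The point class lies in $I^2$ and $I^3=0$, which proves the first claim. The Euler field of $M\times T^2$ is congruent to $\Eu\otimes1$. The even graded pieces consist of two copies of $H^{\ev}(M)$ and two copies of $H^{\odd}(M)$, which proves the second.
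\end{proof}

The blow-up of $M\times T^2$ along $Z\times T^2$ is $\tM\times T^2$. Applying Proposition \ref{P:even} to $M$ and to $M\times T^2$, we arrive at the following result.

\begin{theorem}\label{T:invariance}
Let $M$ and $M'$ be birational. If $M$ is non-uniruled, then so is $M'$, and
$$\rho_0(M')=\rho_0(M),\qquad\rho_1(M')=\rho_1(M).$$
\end{theorem}

\section{Holomorphic Forms and the Principal Ranks}\label{S:kahler}

On a K\"ahler manifold, holomorphic forms of odd degree force $\rho_1$ to be positive. To see this we need two known facts about a compact K\"ahler manifold $(X,\omega)$.

The first is the theorem of Koll\'ar and Ruan \cite{Ko,Ru}; see \cite{Vo08} for the K\"ahler setting. If $X$ is covered by rational curves, then some invariant $\langle\pt,[\omega]^2,\dots,[\omega]^2\rangle_d$ with $d\neq0$ is nonzero. The proof counts curves of least area through a very general point. These are unobstructed, so the result does not depend on the construction of the virtual class.

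The second is that the union of the rational curves of area at most a given constant is a closed analytic subset of $X$. This follows from the compactness of the space of cycles of bounded volume \cite{Fu78,Fu81}.

\begin{theorem}\label{T:kahler}
If a compact K\"ahler manifold $X$ is non-uniruled in the sense of Section \ref{S:point}, then
$$\rho_1(X)\geq2\sum_{p\ \odd}h^{p,0}(X)\geq2-2\Td(X).$$
Consequently, a non-uniruled symplectic manifold $M$ with
$$\dim H^{\odd}(M)<2-2\Td(M)$$
is not birational to any K\"ahler manifold.
\end{theorem}
\begin{proof}
Let $n=\dim_\C X$. Let $U\subset H^*(X)$ be the graded ideal of classes which restrict to zero on every proper closed analytic subset $\Sigma$. Such a subset is a neighbourhood retract, and has a subanalytic triangulation in which each open simplex lies in a complex submanifold of dimension less than $n$. A form of type $(n,k)$ or $(k,n)$ vanishes on these submanifolds, so it integrates to zero on every cycle in $\Sigma$. Thus $U$ contains $H^{n,n-p}$ and $H^{n-p,n}$ for all $p$. Both spaces have degree $2n-p$ and dimension $h^{p,0}$, whence
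$$\dim U^{\odd}\geq2\sum_{p\ \odd}h^{p,0}.$$

By the theorem of Koll\'ar and Ruan, $X$ is not covered by rational curves. So for each $d\neq0$ the genus zero stable maps of class $d$ have image in a proper closed analytic subset. By the support property, all invariants with $d\neq0$ and an insertion from $U$ vanish. Hence $(\Eu-\tau^0)\star$ acts on $U\otimes\Lambda_X$ as the cup product with $\Eu-\tau^0$. This class has no component of degree zero, so the action preserves $U^{\odd}\otimes\Lambda_X$ and is nilpotent there. Therefore $\rho_1(X)\geq\dim U^{\odd}$. The second inequality follows from $\Td(X)=\sum(-1)^ph^{p,0}$ and $h^{0,0}=1$.

Finally, suppose that a non-uniruled $M$ is birational to a K\"ahler manifold $X$. By Theorem \ref{T:invariance} and Lemma \ref{L:todd}, $X$ is non-uniruled and
\[\dim H^{\odd}(M)\geq\rho_1(M)=\rho_1(X)\geq2-2\Td(X)=2-2\Td(M).\qedhere\]
\end{proof}

\section{Examples}\label{S:examples}

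It remains to find simply connected non-uniruled manifolds with vanishing Todd genus and no odd cohomology. We resolve a finite quotient of a solvmanifold, as was done for nilmanifolds in \cite{FM,BFM}. In dimension six the result is a Borcea--Voisin threefold \cite{Vo93} twisted by hyperbolic monodromy, and the twist removes the odd cohomology. Fix $n\geq3$ and put $m=n-2$.

\begin{example}\label{X:solv}
The matrices
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad B=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$$
preserve the area form $\sigma$ of $T^2=\R^2/\Z^2$ and satisfy $BAB^{-1}=A^{-1}$. Let $S$ be the quotient of $\R^{2m}\times T^2\times T^2$ by the action of $\Z^{2m}$ given by
$$k\cdot(t,x_1,x_2)=(t+k,A^{k_1}x_1,A^{k_2}x_2).$$
This is a $T^4$-bundle over $T^{2m}$, of dimension $2n$, with symplectic form
$$\omega=\sum_{i=1}^m dt_{2i-1}\wedge dt_{2i}+\sigma_1+\sigma_2.$$
The map $(t,x_1,x_2)\mapsto(-t,Bx_1,Bx_2)$ descends to a symplectomorphism $g$ of order four.

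We have $S=Y\times Y\times T^{2m-2}$, where $Y$ is the mapping torus of $A$. As $1$ is not an eigenvalue of $A$, the classes of $1$, $dt$, $\sigma$ and $dt\wedge\sigma$ form a basis of $H^*(Y)$. So $S$ has the cohomology algebra and symplectic class of $T^{2m}\times S^2\times S^2$, and $g$ acts on $H^k(S)$ by $(-1)^k$.

The vectors $\partial/\partial t_{2i-1}$ and the expanding directions of $A$ in the two factors span a Lagrangian subbundle of $TS$. It is a sum of oriented lines, so $TS$ is trivial as a complex bundle.
\end{example}

\begin{example}\label{X:kummer}
The involution $g^2$ sends $(t,x_1,x_2)$ to $(t,-x_1,-x_2)$. Its fixed set $F$ consists of the 2-torsion points of the fibres. Since $A$ permutes the three nonzero 2-torsion points of $T^2$ cyclically, $F$ has four components, distinguished by which of $x_1$ and $x_2$ vanish. Each is a torus which finitely covers the base, and each is preserved by $g$. Thus $g$ acts on $H^k(F)$ by $(-1)^k$.

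Let $S'=S_{g^2}$ be the resolved quotient. It is a bundle of Kummer K3 surfaces over $T^{2m}$, and $g$ induces a symplectic involution $\iota$ of $S'$ covering $t\mapsto-t$. By Lemma \ref{L:quotient}, $\iota$ acts on $H^k(S')$ by $(-1)^k$, and $c_1(S')=0$. The tangent and normal bundles of $F$ have vanishing Chern classes and $\dim F>0$, so the same lemma gives $\Td(S')=0$.

We claim that the fixed set $F'$ of $\iota$ is a finite union of 2-spheres. A fixed point of $\iota$ lies over the image in $S/g^2$ of a point $y$ with $gy\in\{y,g^2y\}$, and then $gy=y$. There are finitely many such points. They belong to $F$ and lie over points $t=k/2$ with $k\in\Z^{2m}$. At such a point $g$ acts on the normal space of $F$ by
$$C=A^{k_1}B\oplus A^{k_2}B.$$
Since $A^{j}B=A^{j/2}BA^{-j/2}$, the map $C$ is a complex structure compatible with $\omega$. It commutes with the $g$-invariant compatible complex structure used in the resolution, and two commuting compatible complex structures are equal. So $g$ acts by the scalar $i$, and $\iota$ fixes the whole exceptional sphere over $y$. This proves the claim.
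\end{example}

\begin{example}\label{X:N}
Let $N=S'_\iota$ be the resolved quotient of $S'$, and let $E$ be its exceptional hypersurface. Here $r=n-1$.

\vskip6pt
\noindent{\bf Cohomology.} The involution $\iota$ fixes no nonzero odd class of $S'$, and $F'$ has no odd cohomology. By Lemma \ref{L:quotient}(1), $H^{\odd}(N)=0$.

\vskip6pt
\noindent{\bf Todd genus.} A sphere $P\subset F'$ with normal bundle $\nu$ contributes
$$2^{-r-1}\langle c_1(P)+c_1(\nu),[P]\rangle=2^{-r-1}\langle c_1(S'),[P]\rangle=0$$
to the integral in Lemma \ref{L:quotient}(4). Hence $\Td(N)=0$.

\vskip6pt
\noindent{\bf Fundamental group.} The universal cover of $S'$ is the pulled back K3 bundle over $\R^{2m}$, and $S'/\iota$ is its quotient by $\Z^{2m}\rtimes\Z/2$. This group is generated by the elements covering the maps $t\mapsto k-t$. Each of them has fixed points, namely on the exceptional sphere over $(k/2,0,0)$. By Armstrong's theorem \cite{Ar} the quotient is simply connected, and by Lemma \ref{L:quotient}(2) so is $N$.

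\vskip6pt
\noindent{\bf Rational curves.} By Lemma \ref{L:quotient}(3), $c_1(N)=-\frac{n-3}{2}[E]$. Choose a compatible almost complex structure $J$ for which $E$ is almost complex, and perturb it outside a small closed neighbourhood $V$ of $E$. For a generic perturbation, every simple $J$-sphere not contained in $V$ is regular \cite[Chapter 3]{MS}. If $d$ is the class of such a sphere, positivity of intersections \cite[Section 7]{CM} gives $E\cdot d\geq0$, so $\langle c_1(N),d\rangle\leq0$. These spheres, with one marked point, therefore form countably many manifolds of dimension
$$2n+2\langle c_1(N),d\rangle-4<2n.$$
By Sard's theorem some point of $N\setminus V$ lies on none of them, and hence on no nonconstant $J$-sphere. By Gromov compactness and the support property, $N$ is non-uniruled.

\vskip6pt
\noindent{\bf The Lefschetz property.} Cavalcanti \cite[Theorem 2.1]{Cav} proved that a sufficiently small blow-up along a surface preserves the hard Lefschetz property. The property also passes to the invariant cohomology of a symplectic involution. So it passes to small resolved quotients whenever the fixed set consists of surfaces. Now $S$ has the property, and for $n=3$ the set $F$ consists of surfaces, so $S'$ has it too. For larger $n$ we may take $S'$ to be the product of the six-dimensional one with $T^{2n-6}$, with the same conclusion. Since $F'$ consists of spheres, $N$ has the hard Lefschetz property when the resolutions are small enough.
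\end{example}

For this manifold $\dim H^{\odd}(N)=0$ and $2-2\Td(N)=2$. Theorem \ref{T:kahler} now gives our main result.

\begin{theorem}\label{T:main}
For every $n\geq3$ there is a simply connected closed symplectic manifold of dimension $2n$ which has the hard Lefschetz property and is not birational to any K\"ahler manifold. In particular, it is not birationally cobordant to any K\"ahler manifold.
\end{theorem}

In dimension six the manifold $N$ is also formal, by Miller's theorem \cite{Mi}.

\begin{example}
Fine and Panov \cite{FP13} constructed simply connected symplectic 6-manifolds with $c_1=0$, $b_3=0$ and arbitrarily large $b_2$. Let $M$ be the product of one of them with any number of K3 surfaces, possibly none. Since $c_1(M)=0$, the dimension axiom shows that $\alpha\star\beta$ has components only in degrees at least $\deg\alpha+\deg\beta$. So $M$ is non-uniruled and $(\Eu-\tau^0)\star$ is nilpotent, whence $\rho_0(M)=\dim H^{\ev}(M)$. Moreover $\Td(M)=0$ and $H^{\odd}(M)=0$. By Theorems \ref{T:invariance} and \ref{T:kahler}, in each dimension $4k+2\geq6$ there are infinitely many birational classes of simply connected symplectic manifolds which contain no K\"ahler manifold.
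\end{example}

\end{document}
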